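# Normal surfaces dominated by the projective plane are quotients of it

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. A *log del Pezzo surface* is a normal projective surface with quotient singularities and ample anticanonical class.

**Previous results.** Lazarsfeld [L] proved that a smooth finite image of $\mathbb P^n$ is $\mathbb P^n$. The main theorem of Gurjar, Pradeep and Zhang [GPZ] states that a normal *Gorenstein* surface dominated by $\mathbb P^2$ is a quotient $\mathbb P^2/G$, with one possible exception $V_8'$. Their Conjecture 2 predicts that every log del Pezzo surface dominated by $\mathbb P^2$ is the quotient of a weighted projective plane by the fundamental group of its smooth locus.

A closely related problem concerns endomorphisms. Nakayama [N1] determined the normal projective surfaces with an endomorphism of degree $>1$, except for log del Pezzo surfaces of Picard number one. Joshi [J] settled the Gorenstein surfaces in this class other than $V_8'$, and Totaro [T] settled $V_8'$.

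**New results.** We solve both problems without a Gorenstein hypothesis and without exceptions.

**Theorem A.** *For a normal projective surface $X$ the following are equivalent.*

1. *There is a non-constant morphism $\mathbb P^2\to X$.*
2. *$X\cong\mathbb P(a,b,c)/\Gamma$, where $a,b,c$ are pairwise coprime and $\Gamma\cong\pi_1(X_{\rm reg})$ is a finite group acting freely in codimension one.*
3. *$X\cong\mathbb P^2/G$ for a finite group $G\subset \mathrm{PGL}_3(\mathbb C)$.*

In particular, Conjecture 2 of [GPZ] is true.

An endomorphism $f$ is *int-amplified* if $f^*A-A$ is ample for some ample $A$. In Picard number one this just means $\deg f>1$.

**Theorem B.** *A log del Pezzo surface has an int-amplified endomorphism if and only if it is the quotient of a projective toric surface by a finite group acting freely in codimension one.*

This settles the case left open in [N1]. Both theorems follow from the next one. The invariant $\sigma$ is defined in §2.

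**Theorem C.** *Let $X$ be a log del Pezzo surface with $\rho(X)=1$ and $\pi_1(X_{\rm reg})=1$. Assume*
$$H^i(X,\Omega_X^{[1]}(A))=0\quad\text{for all } i>0 \text{ and all ample Weil divisors } A. \tag{BV}$$
*Then either $X$ is a weighted projective plane with pairwise coprime weights, or $X$ contains an irreducible curve $C$ with $\sigma(C)<0$ satisfying one of the following:*

* *(i) $(X,C)$ is not log canonical;*
* *(ii) $K_X+C\sim0$ and $e_{\rm orb}(X\setminus C)\ne0$.*

The use of Bott vanishing (BV) follows Kawakami–Totaro [KT] and Joshi [J]. The invariant $\sigma$ is motivated by the positivity of the tangent bundle in Lazarsfeld's proof.

We use no result of [GPZ], so we also obtain an independent proof in the Gorenstein case. This is worth noting because Lemma 9 of the arXiv version of [GPZ] is incorrect. The quotient $(\mathbb C^2\times\mathbb C^*)/G$ there is factorial, since the character of the coordinate on $\mathbb C^*$ generates $\mathrm{Hom}(G,\mathbb C^*)$.

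**Conventions.** Each point $P$ of a surface with quotient singularities has a *chart* $(\mathbb C^2,0)\to(\mathbb C^2,0)/G_P\cong(X,P)$, where $G_P\subset \mathrm{GL}_2$ acts freely off the origin. The local analytic class group has order $r_P=|G_P^{\rm ab}|$. We put
$$e_{\rm orb}(U)=e(U)-\sum_{P\in U}(1-1/|G_P|).$$
All twists by Weil divisors are reflexive, that is, computed by taking invariants in the charts.

## 2. An invariant of curves

Let $C$ be an irreducible curve on a projective surface $X$ with quotient singularities. For a branch $c$ of $C$ at $P$, choose a branch $\beta$ over it in the chart. Let $g_c$ be the degree of $\beta\to c$, which is the order of the stabilizer of $\beta$. Let $s_c$ be the intersection number of $\beta$ with the sum of all the other branches of the preimage of $C$. Define
$$\sigma(C)=C^2-\sum_c \frac{s_c}{g_c}.$$
The point $P$ contributes $|G_P|^{-1}\sum_{\beta\ne\beta'}\beta\cdot\beta'$ to the sum, where $(\beta,\beta')$ runs over ordered pairs. So if the preimage of $C$ in the chart at $P$ has at least $n$ branches, then
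$$\sigma(C)\le C^2-\frac{n(n-1)}{|G_P|}.\tag{1}$$

**Lemma 1.**

*(a) $\sigma(C)\ge -K_X\cdot C-2$.*

*(b) Let $f:X'\to X$ be a finite surjective morphism of such surfaces. If $D$ is a component of $f^*C$ of multiplicity $m$, and $d=\deg(D\to C)$, then $m\,\sigma(D)\le d\,\sigma(C)$.*

*Proof.* (a) Let $\varphi$ be an equation of the preimage of $C$ in a chart. The residue of $dz_1\wedge dz_2/\varphi$ has a pole of order $2\delta(\beta)+s_c$ on the normalization of $\beta$. Applying this to a Cartier multiple of $K_X+C$, and writing $\bar C$ for the normalization of $C$, we get
$$(K_X+C)\cdot C=2g(\bar C)-2+\sum_c\frac{2\delta(\beta)+s_c+g_c-1}{g_c}\ \ge\ -2+\sum_c\frac{s_c}{g_c}.$$

(b) Write $f^*C=mD+D'$. Punctured balls in $\mathbb C^2$ are simply connected, so $f$ lifts locally to a finite map $F$ of charts. Let $c'$ be a branch of $D$ mapping to a branch $c$ of $C$ with degree $e$. Choose $\gamma$ over $c'$ and put $\beta=F(\gamma)$. The degree of $\gamma\to\beta$ is $e\,g_{c'}/g_c$.

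The divisor $F^*(\sum_{\beta'\neq\beta}\beta')$ does not contain $\gamma$, and it is bounded above by the preimage of $f^*C$. If $\widehat D'$ denotes the preimage of $D'$ in the chart, the projection formula gives
$$\frac{e\,g_{c'}}{g_c}\,s_c\le m\,s_{c'}+\gamma\cdot\widehat D'.$$
Divide by $g_{c'}$ and sum over all $c'$:
$$d\,(C^2-\sigma(C))\le m\,(D^2-\sigma(D))+D\cdot D'.$$
Since $dC^2=D\cdot f^*C=mD^2+D\cdot D'$, the claim follows. ∎

By (a), $\sigma>0$ for every irreducible plane curve. By (b), **$\sigma>0$ for every irreducible curve on a finite image of $\mathbb P^2$.**

## 3. Local computations

Let $P$ be a quotient singularity and $r=r_P$. Let $\Lambda$ be the lattice spanned by the exceptional curves of its minimal resolution, so that the local class group is $\Lambda^*/\Lambda$. We use the classical description of the resolution graphs [B].

**Lemma 2.** *If the canonical class $K$ generates $\Lambda^*/\Lambda$, then $r$ is odd.*

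*Proof.* Otherwise there is $x\in\Lambda$ with $x/2\in\Lambda^*\setminus\Lambda$. Then $x^2$ is even, so $K\cdot x$ is even. Thus $x/2$ pairs trivially with a generator under the nondegenerate pairing on $\Lambda^*/\Lambda$, which is impossible. ∎

If $r$ is odd, then $G_P$ has no quotient of order two, so its image in $\mathrm{PGL}_2$ is cyclic, $A_4$ or $A_5$. We call $P$ *cyclic*, *tetrahedral* or *icosahedral* accordingly. In these cases $|G_P|=r$, $8r$ or $120r$, respectively. If $r=1$, then $P$ is the $E_8$ singularity.

For an exceptional curve $E$, let $\ell\in(0,1]$ be its log discrepancy. Let $\alpha$ be the diagonal entry at $E$ of minus the inverse of the intersection matrix. Both lie in $\frac1r\mathbb Z$. Cramer's rule and the adjunction equations give the following formulas. Determinants are those of minus the intersection matrix, and the empty chain has determinant $1$.

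*Chains.* If the parts on the two sides of $E$ have determinants $p,q$, then
$$\alpha=\frac{pq}{r},\qquad \ell=\frac{p+q}{r},\qquad \gcd(p,q)\mid r .$$

*Stars.* Let the three arms have determinants $n_1,n_2,n_3$. Put $\varepsilon=r/(n_1n_2n_3)$ and $\theta=\sum 1/n_i-1$. Suppose $E$ lies on an arm of determinant $n$. Let $p$ be the determinant of the part of the arm beyond $E$, and $p'$ that of the part strictly between the centre and $E$. For the central curve, put $p=n$ and $p'=0$. Then
$$\alpha=\frac{pp'}n+\frac{p^2}{n^2\varepsilon},\qquad \ell=\frac{p'}n+\frac{p\theta}{n\varepsilon}.$$
Tetrahedral points have arms $(2,3,3)$ and $\theta=1/6$. Icosahedral points have arms $(2,3,5)$, $\theta=1/30$, and $r$ prime to $30$.

**Lemma 3.** *One always has $\alpha-\ell\ge-1/r$. If $r>1$ is odd, then:*

*(a) If $\ell=1/r$, then $P$ is icosahedral and $E$ is the central curve.*

*(b) If $\alpha=2\ell$, then either $3$ divides both $r$ and $r\ell$, or $(r,r\ell)=(13,7)$.*

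*Proof.* For a chain, $r(\alpha-\ell)=(p-1)(q-1)-1$. For a star, $\theta\le1/n$, so $\alpha\ge\ell$.

(a) For a chain, $r\ell\ge2$. In the tetrahedral case, $r\ell=(p'r+3p)/n>1$. In the icosahedral case, $r\ell=(p'r+p)/n$ and $r\ge7$, so $r\ell=1$ forces $p'=0$.

(b) For a chain the condition reads $(p-2)(q-2)=4$. As $r$ is odd, $\{p,q\}=\{3,6\}$, so $3$ divides $r$ and $r\ell=9$. For a star,
$$\alpha-2\ell=\frac{(p-2)p'}n+\frac p{n\varepsilon}\Big(\frac pn-2\theta\Big),$$
which is positive when $p\ge2$. Hence $p=1$ and $p'\varepsilon=1/n-2\theta$. In the tetrahedral case this gives $n=2$, $r=3$, $\ell=1$. In the icosahedral case it gives $p'r=13,8,4$ for $n=2,3,5$. So $n=2$, $r=13$ and $\ell=7/13$. ∎

## 4. The Cox ring and Riemann–Roch

In §§4–6, $X$ satisfies the hypotheses of Theorem C.

The surface $X$ is rational, with $e(X)=3$. Since $\pi_1(X_{\rm reg})=1$, the class group is torsion-free. So $\mathrm{Cl}(X)=\mathbb ZH$ with $H$ ample. Write $-K_X\sim kH$, and denote the twist by $mH$ by $(m)$. Then $T_X\cong\Omega^{[1]}_X(k)$.

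The exceptional curves span a primitive sublattice of the unimodular Picard lattice of the minimal resolution. Therefore $\mathrm{Cl}(X)$ surjects onto the direct sum of the local class groups. So the $r_P$ are pairwise coprime, and $H$ generates each local class group. Put $r=\prod r_P$. The orthogonal complement of the sublattice is generated by the pullback of $rH$ and has discriminant $r$. Hence
$$H^2=1/r.$$

By Kawamata–Viehweg vanishing and Serre duality, $H^1(\mathcal O(m))=0$ for all $m$, and $H^2(\mathcal O(m))=0$ for $m>-k$. The Cox ring
$$R=\bigoplus_m H^0(X,\mathcal O(m))$$
is thus a three-dimensional Cohen–Macaulay graded UFD. Its homogeneous prime elements correspond to the irreducible curves on $X=\operatorname{Proj}R$.

Put $h(m)=\dim R_m$ and $h'(m)=h^0(\Omega_X^{[1]}(m))$. Let $\nu(m)$ be the number of points $P$ with $r_P\nmid m$. We have $h'(0)=0$, because reflexive forms extend to the rational resolution. For $m<0$ we have $h'(m)=0$ by duality and (BV).

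**Lemma 4.** *For $m>0$, $\;h'(m)=h(m)+h(m-k)+\nu(m)-3$.*

*Proof.* The orbifold Riemann–Roch theorem [K] says that an orbifold vector bundle $V$ on $X$ satisfies
$$\chi(V)=\int \mathrm{ch}(V)\,\mathrm{td}(T_X)+\sum_P\frac1{|G_P|}\sum_{g\ne1}\frac{\mathrm{tr}(g\mid V_P)}{\det(1-g\mid T^*_P)}.$$
Apply it to $\mathcal O(m)-\Omega^{[1]}_X(m)+\mathcal O(m-k)$. The integral is $\int c_2=e_{\rm orb}(X)$. The term at $P$ is $|G_P|^{-1}\sum_{g\neq1}\lambda(g)$, where $\lambda$ is the character of $\mathcal O(m)$ at $P$. This equals $1-1/|G_P|$ if $r_P\mid m$, and $-1/|G_P|$ otherwise. The total is therefore $3-\nu(m)$. By the vanishing statements above and (BV), the left side is $h(m)-h'(m)+h(m-k)$. ∎

Let $j\geq1$ be the least integer with $h'(j)\neq0$. By minimality, a nonzero section of $\Omega_X^{[1]}(j)$ has no divisorial zeros.

If $j\ge2$, Lemma 4 gives $\nu(1)\le3$. In that case we list the numbers $r_P>1$, padded with $1$'s, as $r_1\le r_2\le r_3$. Lemma 4 then gives
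$$h(m)+h(m-k)\ge\#\{i:r_i\mid m\}\quad\text{for } m>0,\text{ with equality for }m<j.\tag{2}$$

**Lemma 5.** *Suppose $r=r_1r_2r_3$, where $r_3=\max r_P$. Let $x\in R_{r_1}$ and $y\in R_{r_2}$ be nonzero and not both powers of one prime, up to scalars. Then $B=R/(x,y)$ is a graded subring of $\mathbb C[T]$, with $\deg T=r_3$. If $B_{r_3}\neq0$, or if $r_1+r_2<k+r_3$, then $X\cong\mathbb P(r_1,r_2,r_3)$.*

*Proof.* Choose non-associate primes $x'\mid x$ and $y'\mid y$, of degrees $d_1,d_2$. The ring $B'=R/(x',y')$ is Cohen–Macaulay of dimension one. Since $h(m)\sim m^2/2r$, its Hilbert series is asymptotic to $\frac{d_1d_2}{r}(1-t)^{-1}$ as $t\to1$.

A minimal prime $\mathfrak p$ of $B'$ corresponds to a point $P\in X$. The ring $B'/\mathfrak p$ is a graded subring of $\mathbb C[T]$, with $\deg T=r_P$, containing all high powers of $T$. Additivity of multiplicities gives
$$\frac1{r_3}\ \ge\ \frac{d_1d_2}r=\sum_{\mathfrak p}\frac{\mathrm{length}\,B'_{\mathfrak p}}{r_P}\ \ge\ \frac1{r_3}.$$
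So equality holds throughout. Hence $B=B'$, and this ring has a single minimal prime, with length one and $r_P=r_3$. Being Cohen–Macaulay, $B$ is a domain. This proves the first assertion.

If $T\in B$, then $R$ is generated by $x$, $y$ and a lift of $T$, so it is a polynomial ring. Finally, the degree $n$ part of $H^1_{\mathfrak m}(B)=\mathbb C[T^{\pm1}]/B$ injects into
$$H^3_{\mathfrak m}(R)_{n-r_1-r_2}=H^2(X,\mathcal O(n-r_1-r_2)).$$
If $r_1+r_2<k+r_3$, this group vanishes for $n=r_3$, so $T\in B$. ∎

**Corollary 6.** *If $j\ge2$ and $r_2<\min(j,k)$, then $X\cong\mathbb P(r_1,r_2,r_3)$.*

*Proof.* By (2) there are nonzero $x\in R_{r_1}$ and $y\in R_{r_2}$. If $r_1=1$, then $h(r_2)\ge2$, and we choose $y\notin\mathbb Cx^{r_2}$. If $r_1>1$, then $h(1)=0$ and the two degrees are coprime. In either case $x,y$ are not powers of one prime. Since $r_1+r_2<k+r_3$, Lemma 5 applies. ∎

## 5. Proof of Theorem C when $j\le k$

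We show that in this case $X$ is a weighted projective plane.

The Atiyah sequence of the orbifold line bundle $\mathcal O(1)$ gives exact sequences
$$0\to\mathcal O(m)\to\mathcal E(m)\to T_X(m)\to0,$$
where $H^0(\mathcal E(m))$ is the space of derivations of $R$ of degree $m$. Since $H^1(\mathcal O(m))=0$, a nonzero section of $\Omega^{[1]}_X(j)=T_X(j-k)$ lifts to a derivation of degree $j-k$.

If $j<k$, this derivation is locally nilpotent. If $j=k$, the linear algebraic group of graded automorphisms of $R$ has dimension at least two, so it contains $\mathbb G_a$ or a two-dimensional torus. This leaves two cases.

**Case 1: $R$ has a nonzero locally nilpotent derivation $\delta$ of degree $j-k$.**

We use three standard facts [F, Ch. 1]: $\ker\delta$ has transcendence degree two; every factor of a nonzero element of $\ker\delta$ lies in $\ker\delta$; and $f\mid\delta f$ implies $\delta f=0$.

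Since $\delta$ is not a multiple of the Euler derivation, it induces a nonzero section $\omega$ of $\Omega^{[1]}_X(j)$. The field $\mathbb C(X)^\delta$ has transcendence degree one and is algebraically closed in $\mathbb C(X)$. By Lüroth's theorem it equals $\mathbb C(f/g)$, with $f,g\in R_d$ coprime. From $g\,\delta f=f\,\delta g$ we get $f,g\in\ker\delta$.

Every member of the pencil $\langle f,g\rangle$ has irreducible support. Indeed, two distinct prime factors $x,y$ of one member would lie in $\ker\delta$. Then $x^{\deg y}/y^{\deg x}$ would be an element of $\mathbb C(f/g)$ with a zero and a pole on the same member, which is impossible.

Let $m_iC_i$ be the multiple members. The form $f\,dg-g\,df$ is a section of $\Omega^{[1]}_X(2d)$ generically proportional to $\omega$, and its divisor of zeros is $\sum(m_i-1)C_i$. Hence
$$j=d\Big(2-\sum_i(1-1/m_i)\Big).$$

Suppose there are at least three multiple members. Since $j>0$, there are exactly three, and $\sum1/m_i>1$. There is then a Galois cover $\mathbb P^1\to\mathbb P^1$ with exactly this branching. By Abhyankar's lemma, its normalized pullback is a nontrivial connected cover of $X$ that is étale in codimension one. This contradicts $\pi_1(X_{\rm reg})=1$.

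So $j=d/m_1+d/m_2$, where we now allow $m_i=1$. Thus $X$ contains two distinct irreducible curves of degrees less than $j$. In particular $j\geq 2$. If $r_2\ge j$, then (2) shows that all homogeneous elements of positive degree less than $j$ are powers of one element, a contradiction. Hence $r_2<j\le k$, and Corollary 6 applies.

**Case 2: $j=k$ and $\mathbb G_m$ acts nontrivially on $X$.**

The generating vector field is a section of $\Omega_X^{[1]}(j)$, so it has isolated zeros. There are therefore exactly $e(X)=3$ fixed points $P_1,P_2,P_3$, and they include all the singular points. Put $r_i=r_{P_i}$, in increasing order.

In each chart the vector field is linearizable, so its zero is reduced. Twisting its Koszul complex and taking invariants gives an exact sequence
$$0\to\mathcal O(m-k)\to\Omega^{[1]}_X(m)\to\mathcal O(m)\to\bigoplus_{r_i\mid m}\mathbb C_{P_i}\to0 .$$
For $m>0$ we have $H^1(\Omega_X^{[1]}(m))=H^2(\mathcal O(m-k))=0$. So $R_m\to\bigoplus_{r_i\mid m}\mathbb C_{P_i}$ is surjective. If $r_i\nmid m$, every divisor of degree $m$ passes through $P_i$.

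Hence for each $i$ there is $x_i\in R_{r_i}$ whose divisor misses $P_i$ and contains the other two fixed points. Apply Lemma 5 to $x_1,x_2$. Both vanish at $P_3$ and $x_3$ does not, so $B_{r_3}\neq0$. Thus $X\cong\mathbb P(r_1,r_2,r_3)$.

## 6. Proof of Theorem C when $j>k$

By Corollary 6 we may assume $r_2\ge k$. Equation (2) gives
$$h(m)=\#\{i:r_i\mid m\}\quad(0<m<k),\qquad h(k)=\#\{i:r_i\mid k\}-1.\tag{3}$$

Some $r_i$ equals $k$. Otherwise $r_2,r_3>k$, so (3) forces $r_1$ to be a proper divisor of $k$ and $h(k)=0$. This contradicts $h(r_1)\ge1$.

Write the three numbers as $k,u,v$, with $u\le v$ and $v\ge k$. Denote the corresponding singular points by $P_k,P_u,P_v$, for those numbers that exceed $1$. Then:

* $H^2=1/(kuv)$.
* $K_X$ is Cartier at $P_k$, so this point is Du Val.
* $u$ and $v$ are odd, by Lemma 2.
* All other singular points are of type $E_8$.

Let $a$ be the least positive integer with $h(a)>0$. There are three possibilities.

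* If $u<k$, then $a=u$ and $v>k$.
* If $u=k$, then $k=u=1$ by coprimality, and $a=1$.
* If $u>k$, then $h(m)=0$ for $0<m\le k$, and (2) gives $h(2k)\ge1$. So $k<a\le2k$.

By minimality of $a$, every $C\in|aH|$ is reduced and irreducible. Its arithmetic genus is $h^2(\mathcal O(-a))=h(a-k)$, which is $1$ if $a=k$ and $0$ otherwise.

### 6.1. The case $a\ne k$

Here $C\cong\mathbb P^1$. A smooth Cartier divisor avoids singular points, so $C$ passes through a singular point $P$ exactly when $r_P\nmid a$.

Let $\tilde C$ be the strict transform of $C$ on the minimal resolution. Since $C$ is smooth, over each such $P$ the curve $\tilde C$ meets exactly one exceptional curve, once and transversally. Let $\alpha_P,\ell_P$ be the invariants of that curve from §3. Then
$$C^2=\tilde C^2+\sum\alpha_P,\qquad -K_X\cdot C=\tilde C^2+2-\sum(1-\ell_P).$$
Write $\alpha_P-\ell_P=w_P/r_P$. By Lemma 3, $w_P$ is an integer $\ge-1$. We obtain
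$$\sum\ell_P\equiv\frac a{uv}\pmod{\mathbb Z},\tag{4}$$
$$-2+\sum\Big(1+\frac{w_P}{r_P}\Big)=\frac{a(a-k)}{kuv}.\tag{5}$$
For the rest of §6.1 we drop the ordering of $u$ and $v$.

**Subcase 1: $a\in\{u,v\}$.** Say $a=u$. Then $u\le2k$ and $v>k$. The curve $C$ passes through $P_v$, and possibly through $P_k$, where $\ell=1$. By (4), $\ell_{P_v}=1/v$. By Lemma 3(a), $P_v$ is icosahedral and $\tilde C$ meets the central curve away from the arms.

The central curve is the quotient by $A_5$ of the line of tangent directions in the chart, and the arms are attached at the three branch points. So the preimage of $C$ in the chart has $60$ distinct tangent directions. Hence $(X,C)$ is not log canonical, and (1) gives
$$\sigma(C)\le\frac u{kv}-\frac{60\cdot59}{120v}<0.$$
This is alternative (i).

If $a\notin\{u,v\}$, then $u,v>k$ and $k<a\le2k$. Neither $u$ nor $v$ divides $a$, so $C$ passes through both $P_u$ and $P_v$. We show that this cannot happen.

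**Subcase 2: $a\notin\{u,v\}$ and $a<2k$.** Then $k\ge2$, and $C$ also passes through $P_k$. By (5),
$$(k-1)uv-k(u+v)\le a(a-k)\le(2k-1)(k-1).$$
The left side increases with $u$ and $v$. For $k\ge3$ it is at least its value $k^3-4k-2$ at $(u,v)=(k+1,k+2)$, which exceeds $(2k-1)(k-1)$. For $k=2$ we have $a=3$, and $u,v$ are distinct odd numbers $\geq5$, so the left side is at least $11>3$. Both cases are contradictory.

**Subcase 3: $a\notin\{u,v\}$ and $a=2k$.** Now $C$ misses $P_k$, and (5) reads
$$w_{P_u}v+w_{P_v}u=2k.$$
The two coefficients cannot both be non-negative, because $u+v>2k$ and neither $u$ nor $v$ divides $2k$. So we may assume $w_{P_u}=-1$. With $w=w_{P_v}$,
$$v=wu-2k.$$
Since $u\ge3$ and $v>k$,
$$0<\frac wv=\frac1u+\frac{2k}{uv}<1.$$
By (4), $\ell_{P_u}+\ell_{P_v}\equiv w/v-1/u \pmod{\mathbb Z}$. As $u$ and $v$ are coprime, $\ell_{P_v}=w/v$. Therefore $\alpha_{P_v}=2\ell_{P_v}$, and Lemma 3(b) applies.

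If $3$ divides $v$ and $w$, then $3\mid k$, contradicting $\gcd(k,v)=1$. If $(v,w)=(13,7)$, then $13=7u-2k>5u\ge15$, which is also impossible.

### 6.2. The case $a=k=u=1$

Here $C\in|-K_X|$ and $C^2=1/v$. If $v>1$, then $C$ passes through $P=P_v$. If $v=1$, then $h(1)=2$, and $X$ is singular because it is not $\mathbb P^2$. We then choose $C$ through a singular point $P$. In both cases $r_P=v$.

The surface $X\setminus C$ has only $E_8$ singularities, say $n$ of them. Since $C$ has arithmetic genus one, $e(C)\in\{0,1,2\}$. Thus
$$e_{\rm orb}(X\setminus C)=3-e(C)-\tfrac{119}{120}n\ne0.$$
To obtain alternative (ii), it remains to prove $\sigma(C)<0$.

The orbits of $A_4$ and $A_5$ on $\mathbb P^1$ have at least $4$ and $12$ points, respectively. So if $P$ is tetrahedral or icosahedral, (1) gives
$$\sigma(C)\le\frac1v-\frac{12}{8v}<0\qquad\text{or}\qquad\sigma(C)\le\frac1v-\frac{132}{120v}<0.$$

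Now let $P$ be cyclic, so that $|G_P|=v>1$ and $h(1)=1$. Let $\varphi$ be a semi-invariant equation of the preimage of $C$ in the chart. By (1), it suffices to show that $\varphi$ is reducible.

Consider the map $T_X\to\mathcal O(C)/\mathcal O$ given in charts by $\xi\mapsto\xi(\varphi)/\varphi$. Let $\mathcal K$ be its kernel and $\mathcal J$ its image. The sheaf $\mathcal K$ contains $T_X(-C)\cong\Omega_X^{[1]}$, with quotient supported on $C$. Since $h^2(\Omega_X^{[1]})=h'(0)=0$, we get $H^2(\mathcal K)=0$. Also $H^1(T_X)=0$ by (BV). Hence $H^1(\mathcal J)=0$, and
$$\chi(\mathcal J)\ge0=h(1)-1=\chi(\mathcal O(C)/\mathcal O).$$
The cokernel has finite length, so the map is surjective. This means that every function with the same character as $\varphi$ has the form
$$\xi(\varphi)+g\varphi,\qquad \xi\text{ an invariant vector field},\quad g\text{ an invariant function}.\tag{6}$$

Let $z_1,z_2$ be eigencoordinates for $G_P$. Since $K_X+C$ is Cartier, $\varphi$ has the character of $z_1z_2$. Neither coordinate is invariant, so $\varphi$ has no linear term and invariant vector fields vanish at $0$.

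Suppose $\varphi$ is irreducible. Its tangent cone is then a single line, so in suitable eigencoordinates its quadratic part is $cz_1^2$, possibly with $c=0$.

* If $G_P$ is not scalar, invariant vector fields have diagonal linear part. The quadratic part of (6) is then a multiple of $z_1^2$, so $z_1z_2$ is not of the form (6).
* If $G_P$ is scalar, then $z_2^2$ has the character of $\varphi$. The quadratic part of (6) is divisible by $z_1$, so $z_2^2$ is not of the form (6).

Both contradict surjectivity. So $\varphi$ is reducible, and Theorem C is proved. ∎

## 7. Proof of Theorem A

We first recall how finite groups lift to Cox rings. Let $W$ be a projective toric surface with torsion-free class group, and let $\Gamma\subset\mathrm{Aut}\,W$ be finite. By [C, §4], an extension $\hat\Gamma$ of $\Gamma$ by the grading torus acts on the polynomial Cox ring $R$. Like any extension of a finite group by a torus, $\hat\Gamma$ is reductive and contains a finite subgroup $\Gamma_1$ mapping onto $\Gamma$. Choosing a $\hat\Gamma$-stable complement to $R_+^2$ in $R_+$, we may write
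$$\operatorname{Spec}R=\bigoplus_\chi U_\chi,\tag{7}$$
where the $U_\chi$ are the weight spaces of the torus, and $\Gamma_1$ acts linearly and permutes them.

**(1)⇒(2).** A non-constant morphism $\pi:\mathbb P^2\to X$ is finite and surjective. So $X$ has quotient singularities [B, Satz 2.8], and $\rho(X)=1$. The ramification formula shows that $-K_X$ is ample.

The set $\pi^{-1}(X_{\rm reg})$ is simply connected. Hence $\Gamma=\pi_1(X_{\rm reg})$ is finite, and $\pi$ lifts to $\pi':\mathbb P^2\to W$, where $W$ is the normalization of $X$ in the universal cover of $X_{\rm reg}$. The surface $W$ is a log del Pezzo surface with $\rho(W)=1$ and simply connected smooth locus, and $X=W/\Gamma$.

Let $A$ be an ample Weil divisor on $W$. The trace map makes $\Omega^{[1]}_W(A)$ a direct summand of $\pi'_*\big(\Omega^1_{\mathbb P^2}(\pi'^*A)\big)$. This holds over $W_{\rm reg}$ and extends by reflexivity, as in [KT]. Bott vanishing on $\mathbb P^2$ therefore gives (BV) on $W$.

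By Lemma 1, $W$ has no curve with $\sigma<0$. By Theorem C, $W$ is a weighted projective plane with pairwise coprime weights.

**(2)⇒(3).** Write the weights as $r_1,r_2,r_3$, and choose coordinates $x_i$ as in (7). The group $\Gamma_1$ preserves each weight space. Because the weights are pairwise coprime, the weight spaces of weight greater than one are one-dimensional.

Embed $R$ in $\mathbb C[y_1,y_2,y_3]$ by $x_i=y_i^{r_i}$. Every element of $\Gamma_1$ then lifts to a linear transformation of the $y_i$. All such lifts form a finite group $\tilde G$, an extension of $\Gamma_1$ by $\prod\mu_{r_i}$. Its ring of invariants is $R^{\Gamma_1}$. So $X\cong\mathbb P^2/G$, where $G$ is the image of $\tilde G$ in $\mathrm{PGL}_3$.

**(3)⇒(1)** is trivial. ∎

## 8. Proof of Theorem B

We use three known results.

* [KT, Theorem C]: a normal complex projective variety with an int-amplified endomorphism satisfies (BV).
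* [N1, Theorem 1.3]: a log del Pezzo surface with $\rho>1$ and an int-amplified endomorphism is the quotient of a toric surface by a finite group acting freely in codimension one.
* [N2]: if $f$ is a non-isomorphic finite endomorphism of a normal surface germ $S$, and $C$ is a reduced divisor with $f^{-1}(C)=C$, then $(S,C)$ is log canonical.

Let $X$ be a log del Pezzo surface. The group $\Gamma=\pi_1(X_{\rm reg})$ is finite [GZ]. Write $X=W/\Gamma$, where $W$ is the associated cover. It is a log del Pezzo surface with simply connected smooth locus.

**Only if.** An int-amplified endomorphism of $X$ lifts to an int-amplified endomorphism $f$ of $W$, since removing finitely many points from $W_{\rm reg}$ leaves it simply connected. We must show that $W$ is toric. If $\rho(W)>1$, this follows from [N1].

Suppose $\rho(W)=1$ and $W$ is not toric. By [KT] and Theorem C, there is a curve $C$ with $\sigma(C)<0$ satisfying (i) or (ii). Write $f^*H\sim qH$, with $q\ge2$.

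Consider any sequence of irreducible curves $C=C_0,C_1,\dots$ with $f(C_{n+1})=C_n$. Let $m_n$ be the multiplicity of $C_n$ in $(f^n)^*C$. The degree of $C_n\to C$ is $d_n=q^n(H\cdot C_n)/(H\cdot C)$, which tends to infinity. By Lemma 1,
$$-2m_n\le m_n\,\sigma(C_n)\le d_n\,\sigma(C),$$
so $m_n\to\infty$.

Thus $C_n$ lies in the ramification divisor of $f$ for infinitely many $n$. Some curve therefore occurs infinitely often in the sequence, and so all the $C_n$ are periodic. This shows that every curve in the backward orbit of $C$ is periodic. Replace $f$ by an iterate with $f(C)=C$. A periodic curve mapping to $C$ must then equal $C$, so $f^{-1}(C)=C$. Consequently
$$K_W+C=f^*(K_W+C)+\Delta,$$
where $\Delta\ge0$ is the part of the ramification divisor away from $C$.

In case (i), let $\Sigma$ be the nonempty finite set of points at which $(W,C)$ is not log canonical. The displayed formula gives $f^{-1}(\Sigma)\subset\Sigma$. After a further iteration, $f^{-1}(P)=\{P\}$ for each $P\in\Sigma$. The germ of $f$ at $P$ then has degree greater than one, contradicting [N2].

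In case (ii), $\Delta=0$, so $f$ is an orbifold covering of $W\setminus C$. Hence $e_{\rm orb}(W\setminus C)=\deg f\cdot e_{\rm orb}(W\setminus C)$, which contradicts (ii).

**If.** A cover of a toric surface that is étale in codimension one is toric, so $W$ is toric. Use the decomposition (7), and fix $d\ge3$ divisible by $|\Gamma_1|$.

On each $U_\chi$, the forms of degree $d$ invariant under the stabilizer of $U_\chi$ have no common zero except $0$, as one sees from norms of linear forms. By Bertini's theorem, a general such form has no critical point except $0$. Choose one for each $\Gamma_1$-orbit of summands, and transport it to the other summands in the orbit.

The gradients of these forms give a $\Gamma_1$-equivariant map $\bigoplus U_\chi\to\bigoplus U_\chi^*$. Compose it with the analogous map for the dual representation. The result is a $\Gamma_1$-equivariant map $F=(F_\chi)$, where each $F_\chi:U_\chi\to U_\chi$ is homogeneous of degree $q=(d-1)^2$ and vanishes only at $0$.

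The surface $W$ is the quotient of the semistable locus in (7) by the grading torus. Semistability of a point depends only on which of its components are nonzero. So $F$ induces an endomorphism of $W$ that commutes with $\Gamma$ and acts on $\mathrm{Cl}(W)$ as multiplication by $q$. It descends to an int-amplified endomorphism of $X$. ∎
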